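\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\newcommand{\bC}{\mathbb C}\newcommand{\bQ}{\mathbb Q}\newcommand{\bP}{\mathbb P}\newcommand{\bV}{\mathbb V}
\newcommand{\sO}{\mathcal O}\newcommand{\sH}{\mathcal H}\newcommand{\sK}{\mathcal K}
\newcommand{\sL}{\mathcal L}\newcommand{\sM}{\mathcal M}\newcommand{\sN}{\mathcal N}\newcommand{\sE}{\mathcal E}
\newcommand{\Hom}{\operatorname{Hom}}\newcommand{\End}{\operatorname{End}}
\newcommand{\sm}{\mathrm{sm}}\newcommand{\ol}{\overline}

\begin{document}
\title{Arakelov--Parshin rigidity for families of smooth divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the geometric Shafarevich conjecture in its original form, finiteness rather than boundedness, for the smooth members of any linear system on a complex projective manifold with a nonzero holomorphic form of top degree. The main point is a rigidity theorem which requires no hypothesis on the monodromy or on the degenerate members.
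\end{abstract}
\maketitle

\section{Introduction}

Parshin \cite{Par} and Arakelov \cite{Ara} proved that a complex curve carries only finitely many non-isotrivial smooth families of curves of a given genus $g>1$. Their proof has two halves: such families are \emph{bounded}, and each of them is \emph{rigid}.

The first half has been extended to higher dimensions by Bedulev--Viehweg \cite{BV}, Kov\'acs--Lieblich \cite{KL} and, for admissible families of stable minimal models, by Shentu \cite{Sh}. The second half can fail, as the examples of Faltings \cite{Fal} and Viehweg--Zuo \cite{VZ05} show. One therefore wants to know for which varieties Shafarevich's finiteness statement itself survives.

The usual rigidity criteria impose a condition on the individual family. They ask for a nonzero iterated Kodaira--Spencer map \cite{Kov,LTYZ,VZ05}, for few flat endomorphisms \cite{Fal,Pet}, or for a degenerate fiber with suitable isolated singularities \cite{SYZ}. For hypersurfaces in projective space, Engel--Lin--Tayou \cite{ELT} prove finiteness for the Hodge-generic families. We show that for hypersurfaces in a large class of other ambient manifolds, \emph{every} non-constant family is rigid.

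Let $Z$ be a connected complex projective manifold of dimension $n\geq1$ such that
\begin{equation}\label{hyp}
H^0(Z',K_{Z'})\neq0\quad\text{for some connected finite \'etale cover }Z'\to Z.
\end{equation}
This holds, for instance, when $K_Z$ is numerically trivial, when $Z$ has maximal Albanese dimension, and when $Z$ is a complete intersection which is not Fano. Let $L$ be an arbitrary line bundle on $Z$, and let $|L|^{\sm}\subset|L|$ be the open set of smooth members. Our main results are the following.

\begin{thm}[Rigidity]\label{thm_rigid}
Let $C$ and $T$ be smooth connected quasi-projective curves. Every morphism $C\times T\to|L|^{\sm}$ factors through one of the two projections.
\end{thm}

\begin{thm}[Finiteness]\label{thm_finite}
For every complex variety $S$ there are only finitely many non-constant morphisms $S\to|L|^{\sm}$. If $S$ is a smooth curve of genus $g$ with $s$ punctures, their number is bounded in terms of $Z$, $L$, $g$ and $s$.
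\end{thm}

Suppose that $L$ is ample and $K_Z$ is semi-ample. Then $Z$, polarized by a smooth $A\in|L|$, is a stable minimal model, and log smooth families of such pairs are admissible in the sense of \cite{Sh}. For these families, finiteness up to deformation becomes finiteness up to isomorphism. Semi-ampleness plays no role in the proof.

\begin{cor}\label{cor_pairs}
Let $L$ be ample and let $S$ be a normal variety. Up to isomorphism, there are only finitely many non-isotrivial families $(X,A)\to S$, with $X$ and the divisor $A$ smooth and projective over $S$, such that $(X_s,\sO(A_s))\simeq(Z,L)$ for all $s\in S$.
\end{cor}

The ambient manifold may also move. Let $f\colon X\to S$ be a smooth projective family of connected $n$-folds over a smooth variety. We say that $f$ has \emph{full level} if $R^nf_*\bC$ has an irreducible complex subvariation $\bV$ with $\bV^{n,0}\ne0$ and $\bV^{0,n}\neq0$. Here irreducible means irreducible as a local system. This is the case if the Griffiths--Yukawa coupling is nonzero. It is also the case if $p_g(X_s)>0$ and the monodromy on the primitive middle cohomology is absolutely irreducible.

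\begin{thm}[Finiteness in a moving ambient manifold]\label{thm_rel}
Suppose that $f$ has full level, and let $\sL$ be a line bundle on $X$. Only finitely many effective divisors $A\subset X$ are smooth over $S$ and satisfy $\sO(A)\otimes\sL^{-1}\in f^*\mathrm{Pic}(S)$.
\end{thm}

The examples in \S\ref{sec_examples} show that Theorem \ref{thm_rigid} fails for $\bP^3$, for normal crossing divisors, and in codimension two. We do not classify the non-rigid families of hypersurfaces in $\bP^n$, and we do not know whether \eqref{hyp} can be weakened to $\kappa(Z)\geq0$.

For ample divisors in abelian varieties, finiteness is known over number fields by Lawrence--Sawin \cite{LS}, and over finitely generated rings by \cite{JL,JM}. Arithmetic finiteness does not imply rigidity over $\bC$: polarized abelian varieties satisfy the former and violate the latter. Nor does the finiteness of pointed families studied in \cite{JSZ}.

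The proof of Theorem \ref{thm_rigid} runs as follows. A holomorphic $n$-form defines a class in the relative cohomology $H^n(Z,A)$ of every member $A$ of $|L|$, however singular. Let $x$ be the complex conjugate of the derivative of this class along $C$. The monodromy groups of $C$ and $T$ commute, and we deduce that $x$ is flat along $T$. We also deduce that $x$ lifts to $H^n(Z,A)$ at every degenerate member along $T$. The periods of $x$ are then global sections of a negative line bundle on the compactification of $T$. But one of these periods is a nonzero Hodge norm.

The use of commuting monodromy in rigidity questions goes back to Faltings \cite{Fal}, Deligne \cite{Del87} and Peters \cite{Pet}. The relative class is the classical normal function of Poincar\'e, Lefschetz and Griffiths. For Hodge classes, its behavior at singular members was studied by Green--Griffiths \cite{GG}. Boundedness comes from the Viehweg--Zuo method \cite{VZ01}, in the logarithmic form used in \cite{Sh}.

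Section 2 contains the Hodge theory. Section 3 proves rigidity, for both fixed and moving ambient manifolds. Section 4 gives the examples, proves an Arakelov inequality, and deduces the finiteness statements.

\medskip\noindent\textbf{Notation and conventions.}
\begin{itemize}
\item Varieties are irreducible, reduced and defined over $\bC$. For a smooth curve $C$, we write $\ol C$ for its smooth compactification.
\item Cohomology has rational coefficients unless stated otherwise.
\item $|L|$ is the space of lines in $H^0(Z,L)$. Smooth divisors may be disconnected.
\end{itemize}

\section{Relative periods of a holomorphic form}

In this section $Z$ is a connected projective $n$-fold, $L$ is a line bundle on $Z$, and $0\neq\Omega\in H^0(Z,K_Z)$.

\subsection{The relative class}
Let $N\subset H^n(Z)$ be the smallest Hodge substructure whose complexification contains $H^{n,0}(Z)$. For $A\in|L|$, let $H(A)$ be the preimage of $N$ in $H^n(Z,A)=H^n_c(Z\setminus A)$. Let $K(A)$ be the image of the connecting map $\delta\colon H^{n-1}(A)\to H^n(Z,A)$.

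\begin{lem}\label{lem_onto}
For every $A\in|L|$, smooth or not, the sequence
\[0\to K(A)\to H(A)\to N\to0\]
is exact.
\end{lem}
\begin{proof}
Since $\dim A\le n-1$, we have $F^nH^n(A,\bC)=0$ by \cite[8.2.4]{Del74}. So the kernel of $H^n(Z)\to H^n(A)$ is a Hodge substructure containing $H^{n,0}(Z)$, and hence it contains $N$.
\end{proof}

Let $\pi$ be the projection to $|L|$ from the complement of the universal divisor in $Z\times|L|$. The spaces $K(A)\subset H(A)$ are the stalks of constructible subsheaves $\sK\subset\sH\subset R^n\pi_!\bQ$. We use the same letters for their pullbacks.

Over $|L|^{\sm}$, the sheaf $\sH$ is an admissible graded-polarizable variation of mixed Hodge structure \cite{SZ,FF}. The subvariation $\sK$ is pure of weight $n-1$, and $F^n\sK=0$. Thus $\Omega$ lifts uniquely to a holomorphic section $\omega$ of $F^n\sH$. Its value on a relative $n$-cycle $\Gamma$ is $\int_\Gamma\Omega$.

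Write $\langle\ ,\ \rangle$ for the Poincar\'e pairing between $H_c^n(Z\setminus A,\bC)$ and $H^n(Z\setminus A,\bC)$. Consider a morphism $\varphi\colon C\to|L|^{\sm}$ from a smooth connected curve. Near $c\in C$, choose a coordinate $z$ and a holomorphic lift $\sigma(z)\in H^0(Z,L)$ of $\varphi$. Put
\[A=\varphi(c),\qquad \sigma=\sigma(c),\qquad\tau=(\partial_z\sigma)(c),\qquad\omega'=(\nabla_{\partial_z}\omega)(c).\]

\begin{lem}\label{lem_der}
The class $\omega'$ lies in $K(A)^{n-1,0}$. If $\varphi$ is non-constant, then
\[\big\langle\ol{\omega'},[\Omega\tau/\sigma]\big\rangle\neq0\]
for all but finitely many $c$.
\end{lem}
\begin{proof}
Let $\alpha=\operatorname{Res}_A(\Omega\tau/\sigma)\in H^0(A,K_A)$. Up to sign, $\alpha$ is the contraction of $\Omega$ with the normal velocity of $A$. Differentiating $\int_\Gamma\Omega$ as $\partial\Gamma$ moves with the divisor gives $\pm\int_{\partial\Gamma}\alpha$. Hence $\omega'=\pm\delta[\alpha]$. Since $\delta$ is dual to the residue map,
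\[\big\langle\ol{\omega'},[\Omega\tau/\sigma]\big\rangle=\pm2\pi i\int_A\ol\alpha\wedge\alpha .\]
This is nonzero unless $\Omega\tau$ vanishes identically on $A$.

Let $A_0=\operatorname{div}(\sigma_0)$ be the sum of those components of $\operatorname{div}(\Omega)$ which lie in all members of the family. Write $\sigma(z)=\sigma_0\sigma_1(z)$. For all but finitely many $c$, the reduced divisor $A_1=\operatorname{div}(\sigma_1(c))$ has no component in $\operatorname{div}(\Omega)$. If $\Omega\tau$ vanishes on $A$ for such a point $c$, then $(\partial_z\sigma_1)(c)$ vanishes on $A_1$. It is then a multiple of $\sigma_1(c)$, so $d\varphi(c)=0$. This happens at only finitely many points.
\end{proof}

\subsection{The derivative and the monodromy}
We use two standard facts about variations on a smooth connected algebraic curve.
\begin{itemize}
\item A polarizable variation of pure Hodge structure has semisimple monodromy \cite[4.2.6]{Del71}.
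\item (Theorem of the fixed part \cite[4.19]{SZ}.) The global flat sections of an admissible variation carry a mixed Hodge structure for which evaluation at each point is a morphism.
\end{itemize}
Recall also that admissibility is preserved by duals and tensor products \cite{SZ,Kas}.

Keep the notation above, and put $G=\pi_1(C,c)$, $H=H(A)$ and $K=K(A)$. Define the rational subspace
\begin{equation}\label{K0}
K_0=\{y\in K\mid h(y)=0\text{ for all }h\in\Hom_G(H,K)\}.
\end{equation}

\begin{prop}\label{prop_K0}
\begin{enumerate}
\item Every $G$-stable subspace $\Lambda\subset H$ which surjects onto $N$ contains $K_0$.
\item The classes $\omega'$ and $\ol{\omega'}$ lie in $K_0\otimes\bC$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) We have $H/\Lambda\simeq K/(K\cap\Lambda)$. Since $K$ is semisimple, this quotient embeds $G$-equivariantly in $K$. So $\Lambda$ is the kernel of an element of $\Hom_G(H,K)$.

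(2) Let $J$ be the image of the restriction map
\[\Hom_G(H,K)\to\End_G(K).\]
It is a left ideal. By the theorem of the fixed part, restriction is a morphism of mixed Hodge structures. So $J$ is a Hodge substructure of the weight zero Hodge structure $\End_G(K)$. It therefore suffices to show that $u(\omega')=0$ for every $u\in J_\bC$ of pure type $(p,-p)$.

A polarization gives a flat Hermitian form $Q$ on $\sK_\bC$. The Hodge summands are $Q$-orthogonal, and $Q$ is definite on each of them. The $Q$-adjoint $u^\dagger$ is $G$-equivariant of type $(-p,p)$. Hence $w=u^\dagger u$ lies in $J_\bC$ and has type $(0,0)$.

By strictness, $w$ is the restriction of some $\widetilde w\in F^0\Hom_G(H,K)_\bC$. This is a flat map $\sH_\bC\to\sK_\bC$ preserving the Hodge filtration at every point of $C$. Consequently $\widetilde w(\omega)$ is a section of $F^n\sK=0$. Differentiating gives $w(\omega')=0$, and so
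\[Q(u\omega',u\omega')=Q(w\omega',\omega')=0.\]
The vector $u\omega'$ has pure Hodge type, so it vanishes. Thus $\omega'\in K_0\otimes\bC$. Since $K_0$ is rational, the same holds for $\ol{\omega'}$.
\end{proof}

\subsection{Classes that survive every degeneration}
The next lemma is an elementary relative of the Andreotti--Frankel vanishing theorem. It does not require $L$ to be ample.

\begin{lem}\label{lem_van}
Let $\psi\colon\ol T\to|L|$ be a non-constant morphism from a smooth connected projective curve, and let $x$ be a global section of $\psi^*\sH_\bC$. Then
\[\langle x_t,[\eta/\sigma]\rangle=0\]
for every $t\in\ol T$, every equation $\sigma$ of $\psi(t)$, and every $\eta\in H^0(Z,K_Z\otimes L)$.
\end{lem}
\begin{proof}
The expression
\[e(t)=\langle x_t,[\eta/\sigma]\rangle\,\sigma\]
does not depend on the choice of $\sigma$. It therefore defines a section of $\psi^*\sO(-1)$.

We check that $e$ is holomorphic near any $t_0\in\ol T$. Represent $x_{t_0}$ by a closed $n$-form $\beta$ with compact support in $Z\setminus\psi(t_0)$. This support misses $\psi(t)$ for $t$ near $t_0$. So $\beta$ defines a local section of $\psi^*R^n\pi_!\bC$ with the same stalk at $t_0$ as $x$. The two sections agree near $t_0$. For a holomorphic lift $\sigma(t)$ of $\psi$ we obtain
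\[e(t)=\Big(\int_Z\beta\wedge\frac{\eta}{\sigma(t)}\Big)\sigma(t),\]
which is holomorphic. Since $\deg\psi^*\sO(-1)<0$, we conclude that $e=0$.
\end{proof}

\section{Rigidity of families of divisors}

\subsection{Proof of Theorem \ref{thm_rigid}}
Pullback to a finite \'etale cover embeds $|L|$ linearly in another linear system and preserves smoothness. So we may assume that $Z$ has a holomorphic $n$-form $\Omega\neq0$. Suppose that $\varphi\colon C\times T\to|L|^{\sm}$ factors through neither projection.

\emph{Step 1: Compactify in the direction of $T$.}
The rational map $C\times\ol T\dashrightarrow|L|$ has finitely many points of indeterminacy. After removing finitely many points from $C$, we may assume that it is a morphism. By constructibility, we may also assume that $\sH$ is locally constant on $C\times\{t_0\}$ for each $t_0\in\ol T\setminus T$.

Choose $t\in T$ such that $\varphi(\cdot,t)$ is non-constant. Then choose $c\in C$ such that $\varphi(c,\cdot)$ is non-constant and the non-vanishing in Lemma \ref{lem_der} holds for $\varphi(\cdot,t)$ at $c$. We apply the notation of Section 2 to $\varphi(\cdot,t)$ and put $x=\ol{\omega'}$. By Proposition \ref{prop_K0}(2) and the choice of $c$,
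\begin{equation}\label{nonzero}
x\in K_0\otimes\bC,\qquad\langle x,[\Omega\tau/\sigma]\rangle\neq0.
\end{equation}

\emph{Step 2: The class $x$ is invariant along $T$.}
The groups $G=\pi_1(C,c)$ and $G'=\pi_1(T,t)$ act on $H$. Their actions commute and are trivial on $N$. For $\gamma\in G'$, the operator $\gamma-1$ therefore belongs to $\Hom_G(H,K)$. By \eqref{K0}, it kills $K_0$. So $x$ extends to a section of $\sH_\bC$ over $\{c\}\times T$.

\emph{Step 3: The class $x$ extends across the punctures.}
Fix $t_0\in\ol T\setminus T$. Let $i\colon C\times\{t_0\}\to C\times\ol T$ and $j\colon C\times T\to C\times\ol T$ be the inclusions. Choose a path from $t$ into a small punctured disc about $t_0$, and let $\gamma_0\in G'$ be the corresponding loop.

Because $j^*\sH$ is a local system on a product, $i^*j_*j^*\sH$ is the local system on $C$ associated with the $G$-module $H^{\gamma_0}$. By Step 1, the specialization map
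\[i^*\sH\to i^*j_*j^*\sH\]
is a morphism of local systems on $C$. Its image at $c$ is thus a $G$-stable subspace $\Lambda\subset H$.

Specialization commutes with the maps to the constant sheaf $N$. By Lemma \ref{lem_onto}, applied to the divisor $\varphi(c,t_0)$, the space $\Lambda$ surjects onto $N$. Proposition \ref{prop_K0}(1) gives $K_0\subset\Lambda$. Hence some germ of $\sH_\bC$ at $(c,t_0)$ restricts to $x$ on the punctured disc.

\emph{Step 4: Conclusion.}
Choose such a germ at each puncture. Together with Step 2, this gives a section of $\sH_\bC$ over $\{c\}\times\ol T$ whose value at $t$ is $x$. Since $\varphi(c,\cdot)$ is non-constant, Lemma \ref{lem_van} with $\eta=\Omega\tau$ contradicts \eqref{nonzero}. \qed

\subsection{Moving ambient manifolds}

\begin{prop}\label{prop_rel}
Let $f\colon X\to C$ be a family of full level over a smooth connected curve, let $\sL$ be a line bundle on $X$, and let $T$ be a smooth connected curve. Let $\mathcal A\subset X\times T$ be a divisor which is smooth over $C\times T$, with fibers $A_{c,t}\in|\sL_c|$. Then $A_{c,t}$ is independent of $t$.
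\end{prop}
\begin{proof}
Fix $(c,t)$. Put $Z=X_c$, $A=A_{c,t}$, $V=\bV_c$, $G=\pi_1(C,c)$ and $G'=\pi_1(T,t)$.

We first show that $V$ is not a constituent of the semisimple $G$-module $H^{n-1}(A,\bC)$. The subvariation $\bV$ is a direct summand of $R^nf_*\bC$. By the theorem of the fixed part, $\Hom_G(V,H^{n-1}(A,\bC))$ is therefore spanned by maps which shift the first Hodge index by a fixed integer $a$. A nonzero such map is injective, because $V$ is irreducible. Applying it to $V^{n,0}$ and to $V^{0,n}$ gives $n+a\leq n-1$ and $a\geq0$, which is impossible.

The image of $H^n(Z,A;\bC)$ in $H^n(Z,\bC)$ is $G$-stable and contains $V^{n,0}$, so it contains $V$. Taking the preimage of $V$ gives an exact sequence of $(G\times G')$-modules
\[0\to K(A)_\bC\to\widetilde V\to V\to0,\]
with $G'$ acting trivially on $V$. The connecting map $V\to H^1(G',K(A)_\bC)$ is $G$-equivariant. Since $G'$ is finitely generated, its target is a $G$-subquotient of a sum of copies of $H^{n-1}(A,\bC)$. So the connecting map is zero.

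Thus a nonzero form $\Omega\in V^{n,0}$ has a $G'$-invariant lift to $H(A)_\bC$. Apply the theorem of the fixed part on $T$, and then strictness to $H(A)^{G'}\to N$. We find a flat lift of $\Omega$ lying in $F^n$ at every point of $T$. This lift is $\omega$, so $\nabla\omega=0$. By Lemma \ref{lem_der}, the map $T\to|\sL_c|$ is constant.
\end{proof}

\section{Finiteness of families of divisors}

\subsection{The role of the hypotheses}\label{sec_examples}
Put $q_s(x,y)=xy(x-y)(x-sy)$, where $s\neq0,1$.

\begin{exmp}[No holomorphic form of top degree]
The quartics $q_s(x_0,x_1)+q_t(x_2,x_3)=0$ in $\bP^3$ are smooth for all $s,t\neq0,1$. So Theorem \ref{thm_rigid} needs a hypothesis such as \eqref{hyp}. Sums of this kind are the non-rigid families of \cite{VZ05}.
\end{exmp}

\begin{exmp}[Normal crossings and codimension two]
Let $Z$ be the Fermat quintic threefold. For $s^5\neq-1$ and $t^5\neq-1$, the hyperplane sections $A_s=\{x_0=sx_1\}$ and $A'_t=\{x_2=tx_3\}$ are smooth and transversal. Hence rigidity fails for the normal crossing divisors $A_s+A'_t$, and for the smooth curves $A_s\cap A'_t$.
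\end{exmp}

\begin{exmp}[A moving ambient manifold without full level]
The family of K3 surfaces $q_s(x_0,x_1)+x_2^4+x_3^4=0$ contains the infinitely many smooth relative divisors $\{x_2=tx_3\}$, where $t^4\neq-1$. So positivity of the geometric genus is not enough in Theorem \ref{thm_rel}.
\end{exmp}

\subsection{An Arakelov inequality}
Let $C=\ol C\setminus D$ have genus $g$ and $s$ punctures, and assume that $\chi:=2g-2+s\geq0$. The next lemma is a special case of \cite[Theorem 2.13]{Sh}, with a weaker constant. We include the argument, which is that of Viehweg--Zuo \cite{VZ01}.

\begin{lem}\label{lem_VZ}
Let $p\colon W\to\ol C$ be a fibration of a projective manifold with connected $n$-dimensional fibers. Let $B\subset W$ be a smooth horizontal divisor. Suppose that $W$ and $B$ are smooth over $C$, and that $\Sigma=B+p^{-1}(D)_{\mathrm{red}}$ has simple normal crossings. Let $M$ be a line bundle on $\ol C$ with a nonzero map
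\[M^{\otimes m}\to p_*\sO(mK_{W/\ol C}+B),\qquad m\geq2.\]
Then $\deg M\leq n\chi+s$.
\end{lem}
\begin{proof}
Put $\sM=\sO(K_{W/\ol C}+\Sigma)\otimes p^*M^{-1}$. The given map provides a nonzero section of $\sM^{\otimes m}$ vanishing along $B$. Let $\rho\colon Y\to W$ resolve a component of the cover obtained by taking its $m$-th root. We may assume that $h=p\rho$ is smooth outside a finite set $D'\supset D$, and that $h^{-1}(D')$ has normal crossing support.

The root is a section of $\rho^*\sM$ vanishing along $\rho^{-1}(B)$. Multiplication by it cancels logarithmic poles there, and gives maps
\[\rho^*\big(\Omega^k_{W/\ol C}(\log\Sigma)\otimes\sM^{-1}\big)\to\Omega^k_{Y/\ol C}(\log h^{-1}(D')).\]
The same holds for absolute forms. The induced maps
\[F^q:=R^qp_*\big(\Omega^{n-q}_{W/\ol C}(\log\Sigma)\otimes\sM^{-1}\big)\to E^q:=R^qh_*\Omega^{n-q}_{Y/\ol C}(\log h^{-1}(D'))\]
therefore commute with the Kodaira--Spencer maps. On the left, these maps have poles only along $D$. Moreover $F^0=M(-D)$ injects into $E^0$.

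Let $r\leq n$ be the largest integer for which the iterated map
\[M(-D)\otimes T_{\ol C}(-\log D)^{\otimes r}\to E^r\]
is nonzero. Its image lies in the kernel of the Higgs field of $\bigoplus E^q$. Invertible subsheaves of this kernel have degree at most zero \cite{VZ01}. Hence $\deg M-s-r\chi\leq0$.
\end{proof}

Now let $f\colon X\to C$ be a smooth projective family of connected $n$-folds with $p_g>0$, and let $\sL$ be a line bundle on $X$. Extend them to $\ol f\colon\ol X\to\ol C$ and $\ol\sL$, with $\ol X$ smooth and projective. Put $\sE=\ol f_*\ol\sL$. A divisor $A$ as in Theorem \ref{thm_rel} determines a line in the generic fiber of $\sE$, and hence a line subbundle $\sN_A\subset\sE$. This subbundle determines $A$.

\begin{prop}\label{prop_bound}
The degrees of the bundles $\sN_A$ are bounded below. Suppose that $\ol X=Z\times\ol C$ and that $\ol\sL$ is the pullback of $L$. Then, for nonempty $A$,
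\begin{equation}\label{ara}
-\deg\sN_A<2\,(L\cdot P^{n-1})\,(n\chi+s+1),
\end{equation}
where $P$ is any very ample divisor on $Z$.
\end{prop}
\begin{proof}
We may assume that $A\neq\emptyset$. Let $P$ be very ample on $\ol X$, or the pullback of the given divisor in the product case. Let $F$ be a fiber, and put $d=\ol\sL\cdot F\cdot P^{n-1}$. The zero divisor of $\ol f^*\sN_A\to\ol\sL$ is $\ol A+R$, where $\ol A$ is the closure of $A$ and $R$ is vertical.

\emph{Step 1: The vertical part.}
As $\sN_A$ is a subbundle, $R$ contains no whole scheme-theoretic fiber. So $R$ lies over $D$, and $R=0$ in the product case.

For each component $F_i$ of a fiber over $D$, we have $0\leq\ol A\cdot F_i\cdot P^{n-1}\leq d$. Hence the numbers $R\cdot F_i\cdot P^{n-1}$ take only finitely many values. By Zariski's lemma on a general complete intersection surface, these numbers determine $R$ up to rational multiples of fibers. Since $R$ is effective and contains no whole fiber, only finitely many $R$ occur. Fix $e\geq0$ such that $R\leq e\ol f^*D$ for all $A$.

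\emph{Step 2: The singularities of $\ol A$.}
Let $y\in\ol A$. Intersecting $\ol A$ with the fiber through $y$ and with $n-1$ general members of $|P|$ through $y$ shows that $\operatorname{mult}_y\ol A\leq d$. So $(\ol X,\frac1d\ol A)$ is log canonical \cite[9.5.13]{Laz}.

Let $\mu\colon W\to\ol X$ be a log resolution of $\ol A+\ol f^*D$ which is an isomorphism over $X$. Let $B$ be the strict transform of $\ol A$, which we may assume to be smooth. An exceptional divisor with discrepancy $a\geq1$ over $\ol X$ occurs in $\mu^*\ol A$ with multiplicity at most $d(a+1)\leq2da$. Thus, for $m=2d$,
\[mK_W+B\geq\mu^*(mK_{\ol X}+\ol A).\]

\emph{Step 3: The degree bound.}
Fix invertible subsheaves $\lambda\subset\ol f_*\omega_{\ol X/\ol C}$ and $\lambda'\subset\sE$. Steps 1 and 2 give a nonzero map
\[M_0:=\lambda^{\otimes m}\otimes\lambda'\otimes\sN_A^{-1}(-eD)\to(\ol f\mu)_*\sO(mK_{W/\ol C}+B).\]
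Since $\mathrm{Pic}^0(\ol C)$ is divisible, there is a line bundle $M$ of degree $\lfloor\deg M_0/m\rfloor$ with $M^{\otimes m}\subset M_0$. Lemma \ref{lem_VZ} gives $\deg M_0<m(n\chi+s+1)$, which bounds $\deg\sN_A$ below. In the product case, take $\lambda=\lambda'=\sO$ and $e=0$ to obtain \eqref{ara}.
\end{proof}

\subsection{Proof of the finiteness statements}

\begin{proof}[Proof of Theorems \ref{thm_finite} and \ref{thm_rel}]
For Theorem \ref{thm_finite}, pass to an \'etale cover so that $p_g(Z)>0$, and put $X=Z\times S$. In both cases we may shrink $S$, and so assume that it is smooth and affine.

Suppose that there is an infinite sequence of distinct divisors of the kind considered. Restrict to a very general complete intersection curve $C\subset S$. The divisors remain distinct, and in the first case they remain non-constant. The map $\pi_1(C)\to\pi_1(S)$ is surjective, so in the second case the family still has full level. After removing points from $C$, we may assume that $\chi\geq0$.

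Line subbundles of $\sE$ of degree bounded below form a scheme of finite type, open in a finite union of Quot schemes. In the first case we keep only those of negative degree, which correspond to non-constant maps. By Chevalley's theorem, the subbundles whose divisor is smooth over $C$ form a constructible subset.

By Proposition \ref{prop_bound}, such a subset contains the whole sequence. Being infinite, it contains a smooth locally closed curve $T$. The universal subbundle gives a divisor in $X\times T$ which is smooth over $C\times T$ and depends on $t$. This contradicts Theorem \ref{thm_rigid} in the first case, and Proposition \ref{prop_rel} in the second.

It remains to prove the uniform bound in Theorem \ref{thm_finite}. Adding two punctures if necessary, assume that $\chi\geq0$. Choose a family of smooth projective $s$-pointed curves of genus $g$, over a base of finite type, in which every such curve occurs. By \eqref{ara}, the non-constant maps to $|L|^{\sm}$ form a constructible subset of a relative Hom-scheme of finite type. We have just shown that its fibers over the base are finite. Their cardinalities are therefore bounded.
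\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_pairs}]
By \eqref{hyp}, $Z$ is not uniruled. So the linear algebraic group $\Gamma$ of automorphisms of $Z$ preserving the isomorphism class of $L$ is finite.

Let $S'$ be the scheme of isomorphisms from $(Z,L)$ to the polarized fibers of the family. It is unramified over $S$, and finite by the Matsusaka--Mumford theorem \cite{MM}. All its fibers have $|\Gamma|$ points, so it is an \'etale $\Gamma$-torsor. There are only finitely many such torsors, because $\pi_1(S)$ is finitely generated.

The pair $(X,A)$ is determined by $S'$ and a $\Gamma$-equivariant morphism $S'\to|L|^{\sm}$. If the family is not isotrivial, this morphism is non-constant on every component of $S'$. Theorem \ref{thm_finite} leaves only finitely many possibilities.
\end{proof}

\end{document}
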